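\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Oc}{\mathbb{O}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\im}{im}

\title[Octonionic twists and positive curvature]{\textbf{Octonionic twists and positive curvature on homotopy spheres of dimensions 16 and 18}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every family of gauge transformations of the octonionic Hopf bundle defines a homotopy sphere. On each of these spheres we construct a metric of positive sectional curvature together with a transnormal function. It follows that the exotic $16$-sphere admits positive sectional curvature, and that a homotopy $18$-sphere admits positive sectional curvature if and only if it admits positive scalar curvature. We also obtain positive sectional curvature on the $17$-dimensional Kervaire sphere and on half of the $19$-spheres that bound parallelizable manifolds.
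\end{abstract}

\maketitle

\section{Introduction}

Which of the exotic spheres, first found by Milnor \cite{Mil56}, carry metrics of positive sectional curvature? Let $\Theta_n$ be the group of oriented homotopy $n$-spheres. For $n\equiv1,2\pmod 8$ and $n\geq9$, Hitchin \cite{Hit74} showed that the $\alpha$-invariant $\Theta_n\to\Z_2$ is onto and obstructs even positive scalar curvature. No other obstruction is known, and the problem is to decide whether this is the only one.

For a long time the existence results concerned nonnegative curvature in dimension $7$ (\cite{GM74}, \cite{GZ00}, \cite{GKS20}). Positive curvature on the Gromoll-Meyer sphere was proposed in \cite{PW08}, and constructions appear in \cite{Ouy26} and \cite{GFL26}. He, Liu and Yau \cite{HLY26} treated all homotopy $7$-spheres by gluing two positively curved disks. Their strategy has since been applied in dimensions $8$ and $10$ \cite{GG26a}, $9$ \cite{CDNZ26} and $13$ \cite{CDN26}. It also gives some of the exotic spheres in dimensions $11$ \cite{DHZ26} and $15$ \cite{CDZ26}, and in infinitely many dimensions $4k+3$ \cite{GG26b}. To our knowledge, $13$ is the largest dimension containing exotic spheres in which the problem has been decided. In this paper we decide it in dimensions $16$ and $18$.

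In related work, Qian, Tang and Yan \cite{QTY19} realize the Gromoll-Meyer sphere as a family of transnormal hypersurfaces, along which the metric on an $S^3$-factor is scaled by $\sin^2\theta/(1+\frac{2}{r_1}\sin^2\theta)$, and they control the curvature by an explicit formula with nonnegative terms. This profile comes from a quotient by $S^3$, as in Cheeger's deformation \cite{Che73}. Our metrics have a profile of the same form on the fibers of the Hopf fibration $S^7\to S^{15}\to S^8$. There is now no group to divide by, but a direct curvature formula still has the right sign.

Let $\Oc$ be the octonions and let $\xi$ be the rank $8$ bundle over $S^8=\Oc P^1$ whose fibers are the lines $\{(w,yw)\mid w\in\Oc\}$, $y\in\Oc$, and $0\oplus\Oc$. Its unit sphere bundle is $S^{15}$. Write the round metric of $S^{15}$ as $g_H+g_V$, the sum of its horizontal and vertical parts. For $d\geq0$ consider
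$$S^{15+d}=\{(z,x)\in\Oc^2\oplus\R^d\mid |z|^2+|x|^2=1\},\qquad r=|z|.$$
The set $\{r>0\}$ is $Z\times S^{15}$, where $Z=\{(r,x)\mid r>0\}\subset S^d$ is an open hemisphere with round metric $g_Z$. Given a smooth function $\tau(x)\geq0$, put
\begin{equation}\label{metric}
g_\tau=g_Z+r^2g_H+h^2g_V,\qquad h^2=\frac{r^2}{1+\tau r^2}.
\end{equation}
If $d\geq1$, we write $x=(x_0,x')\in\R\oplus\R^{d-1}$. The first result is

\begin{thm}\label{A}
The metric $g_\tau$ extends smoothly to $S^{15+d}$.

(1). If $\tau$ is constant, then $\sec g_\tau\geq\frac{1}{2(1+\tau)}$.

(2). If $\tau=T-\Lambda x_0$ with $\Lambda\geq1$ and $T\geq\Lambda+2\Lambda^2$, then $\sec g_\tau>0$ on the hemisphere $\{x_0\geq0\}$.
\end{thm}

Let $\mathcal G$ be the group of $SO(8)$ gauge transformations of $\xi$. It acts on $S^{15}$, and radially on $\Oc^2\setminus 0$. Fix $j\geq0$ and set $n=16+j$. Represent an element of $\pi_j(\mathcal G)$ by a smooth map $\gamma:\R^j\to\mathcal G$ with $\gamma(x')=\mathrm{id}$ for $|x'|\geq\frac12$. Then
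\begin{equation}\label{twist}
\widehat\gamma(z,x_0,x')=(\gamma(x')z,x_0,x')
\end{equation}
is a diffeomorphism of the band $\{|x_0|\leq\frac12\}\subset S^n$. Cutting $S^n$ along the equator $\{x_0=0\}$ and regluing by $\widehat\gamma$, we obtain a homotopy sphere $\Sigma_\gamma$. Composition of gluing maps corresponds to connected sum, so these spheres form a subgroup $\Gamma_n\subset\Theta_n$.

Recall that a function $F$ is \emph{transnormal} if $|\nabla F|^2$ is a function of $F$, and \emph{isoparametric} if $\Delta F$ is also a function of $F$. The second result is

\begin{thm}\label{B}
Every $\Sigma_\gamma$ has a metric of positive sectional curvature with a transnormal function whose focal set consists of two points. For $n=16$ this function is isoparametric.
\end{thm}

\begin{rem}
The plan of using two disks, on one of which a concave fiber length absorbs the curvature of a connection, comes from \cite{HLY26}. In that approach the disks are quotients by free $S^3$-actions. Here they are supplied by Theorem \ref{A} and by a filling lemma, Lemma \ref{cap}, which needs no symmetry. Isoparametric functions with two focal points on homotopy spheres, without control of the sectional curvature, were constructed in \cite{QT15}.
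\end{rem}

Finally we identify elements of $\Gamma_n$. Denote by $bP_{n+1}\subset\Theta_n$ the subgroup of spheres bounding parallelizable manifolds. Our main result is

\begin{thm}\label{C}
(1). Every homotopy $16$-sphere admits positive sectional curvature.

(2). A homotopy $18$-sphere admits positive sectional curvature if and only if it admits positive scalar curvature, if and only if its $\alpha$-invariant vanishes. These spheres form a cyclic group of order $8$.

(3). At least four oriented homotopy $17$-spheres, including the Kervaire sphere, admit positive sectional curvature. So do the $130816$ oriented homotopy $19$-spheres in $2\,bP_{20}$.
\end{thm}

\begin{rem}
Part (3) does not decide the problem in dimensions $17$ and $19$. Note that the $17$-dimensional Kervaire sphere has no metric of nonnegative curvature invariant under its cohomogeneity one action \cite{GVWZ06}.
\end{rem}

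In Section 2 we compute the curvature of $g_\tau$. Section 3 constructs the metric and the transnormal system on $\Sigma_\gamma$. Section 4 determines the differentiable structures and proves Theorem \ref{C}.

\section{The metrics $g_\tau$ on $S^{15+d}$}

We write $K(E_1,E_2)$ for the sectional curvature multiplied by $|E_1\wedge E_2|^2$. For horizontal vectors $X_i$ and vertical vectors $U_i$ of a Riemannian submersion, we abbreviate
\begin{equation}\label{abm}
a=X_1\wedge X_2,\qquad b=U_1\wedge U_2,\qquad m=X_1\otimes U_2-X_2\otimes U_1.
\end{equation}
We begin with the classical Berger metrics on $S^{15}$. At a point $p$, identify the vertical space isometrically, by rescaling, with $p^\perp$ in the fiber $\R^8$ of $\xi$.

\begin{lem}\label{berger}
For the metric $g_H+qg_V$, $q>0$, with all norms taken in this metric,
$$K(X_1+U_1,X_2+U_2)=(4-3q)|a|^2+q|m|^2+q^{-1}|b|^2+6(1-q)\langle P_aU_1,U_2\rangle,$$
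where $P_a$ is a skew endomorphism of $\R^8$ with $|P_av|=|a||v|$ for all $v$.
\end{lem}

\begin{proof}
In this proof we first measure with the round metric. Extend $X_1,X_2$ to basic fields and let $A$ be O'Neill's tensor. The fibers are totally geodesic, so $A_{X_1}X_2$ is a Killing field $p\mapsto P_ap$ of the fiber. The base has curvature $4$ and the total space has curvature $1$. Hence this field has constant length $|a|$.

Expand $K$ by O'Neill's equations \cite[9.28, 9.69]{Bes87}, and sort the terms by the number of vertical entries. The terms with none give $(4-3q)|a|^2$, and those with four give $q|b|^2$. The terms with three vanish. The terms with one are proportional to $q$ and vanish at $q=1$, so they vanish for all $q$.

The terms with two vertical entries have the form $qK_1+q^2K_2$. Put $L=\langle P_aU_1,U_2\rangle$. The coefficient of $q$ is $2L$ in $R(X_1,X_2,U_1,U_2)$, is $L$ in $R(X_1,U_2,U_1,X_2)$, and is zero in $K(X_1,U_2)$ and $K(X_2,U_1)$. Thus $K_1=6L$. Roundness at $q=1$ gives $K_1+K_2=|m|^2$. These terms therefore add up to $q^2|m|^2+6q(1-q)L$. Passing to the norms of $g_H+qg_V$ gives the formula.
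\end{proof}

\noindent\textbf{Theorem 1.1.} \emph{The metric $g_\tau$ is smooth. (1). For constant $\tau$, $\sec g_\tau\geq\frac1{2(1+\tau)}$. (2). For $\tau=T-\Lambda x_0$ with $\Lambda\geq1$ and $T\geq\Lambda+2\Lambda^2$, $\sec g_\tau>0$ on $\{x_0\geq0\}$.}

\vspace{3mm}
\noindent\textbf{Proof:}
Let $\pi(z_1,z_2)=(2z_2\overline z_1,|z_1|^2-|z_2|^2)$ be the Hopf map on $\Oc^2$. Then $r^4g_V=|z|^2|dz|^2-\frac14|d\pi|^2$ is polynomial. Hence
$$g_\tau=g_0-\frac{\tau}{1+\tau r^2}\,r^4g_V$$
is a smooth metric, depending smoothly on $\tau$. By continuity it suffices to give uniform curvature bounds on $\{r>0\}$. The metric $g_0$ is round, so we assume $\tau>0$. We treat both cases together by allowing $\Lambda=0$.

Put $q=(1+\tau r^2)^{-1}$, so that $h^2=qr^2$ and $1-q=\tau qr^2$. Let $E_i=e_i+X_i+U_i$ with $e_i\in TZ$. Besides (\ref{abm}), the components of $E_1\wedge E_2$ are
$$e_1\wedge e_2,\qquad v=e_1\otimes X_2-e_2\otimes X_1,\qquad u=e_1\otimes U_2-e_2\otimes U_1.$$
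The slices $Z\times\{p\}$ are totally geodesic. The slices $\{\mathrm{pt}\}\times S^{15}$ have the commuting shape operators $e(\log r)\,\mathrm{id}+e(\log\frac hr)\,\mathcal V$, where $\mathcal V$ is the vertical projection. On such a slice,
$$(d^\nabla\mathcal V)(X_1+U_1,X_2+U_2)=-2A_{X_1}X_2+A_{X_1}U_2-A_{X_2}U_1.$$
The inner product of this vector with $X_i+U_i$ is $-3\langle A_{X_1}X_2,U_i\rangle$. In the norms of $g_\tau$ we have $A_{X_1}X_2=\frac{\sqrt q}{r}P_ap$. The Gauss, Codazzi and Riccati equations and Lemma \ref{berger} now give
\begin{align*}
K(E_1,E_2)={}&|e_1\wedge e_2|^2-\frac{\Hess r}{r}(v,v)-\frac{\Hess h}{h}(u,u)\\
&+\frac{4-3q-|dr|^2}{r^2}|a|^2+\Big(\frac q{r^2}-\frac{\langle dr,dh\rangle}{rh}\Big)|m|^2+\frac{1-|dh|^2}{h^2}|b|^2\\
&+6\tau q\,\big\langle P_a(U_1+\lambda(e_1)p),\,U_2+\lambda(e_2)p\big\rangle.
\end{align*}
Here derivatives are taken on $Z$, the Hessians act on the $TZ$-factor, and
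$$\lambda=\pm\frac{1}{\tau r\sqrt q}\,d\log\frac rh=\pm\sqrt q\Big(dr+\frac{r}{2\tau}d\tau\Big).$$
The sign of $\lambda$ will play no role. Since $|\langle P_aw_1,w_2\rangle|\leq|a||w_1\wedge w_2|$, the last line is at least
\begin{equation}\label{cross}
-3\tau q\big(|a|^2+|b|^2+\lambda^2(u,u)\big).
\end{equation}
On $Z$ we have
\begin{gather*}
\Hess r=-rg_Z,\quad |dr|^2=1-r^2,\quad \Hess\tau=\Lambda x_0g_Z,\quad\langle dr,d\tau\rangle=\Lambda rx_0,\\
d\log h=q\Big(\frac{dr}r-\frac{r^2}2d\tau\Big),\qquad -\frac{\Hess h}h=\frac{h^2}2\Hess(r^{-2}+\tau)-3(d\log h)^2.
\end{gather*}
In $-h^{-1}\Hess h-3\tau q\lambda^2$, the terms in $dr^2$ and $dr\,d\tau$ cancel. Substituting (\ref{cross}), we arrive at
\begin{align}\label{main}
K(E_1,E_2)\geq{}&|e_1\wedge e_2|^2+|v|^2+|a|^2+q\Big(1+\frac{\Lambda r^2x_0}2\Big)\big(|m|^2+|u|^2\big)\\
&-\frac{3qr^2}{4\tau}d\tau^2(u,u)+q^2\Big(1+\Lambda r^2x_0+r^4\big(\tau^3-\tfrac14|d\tau|^2\big)\Big)|b|^2.\nonumber
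\end{align}

(1). Here $\Lambda=0$, so $\sec\geq\min\{q,\,q^2(1+\tau^3r^4)\}$, and $q\geq\frac1{1+\tau}$. For $\tau\leq1$ we have $q^2\geq\frac1{2(1+\tau)}$. For $\tau\geq1$, the inequality $(1+\tau r^2)^2\leq(1+\tau^{-1})(1+\tau^3r^4)$ gives $q^2(1+\tau^3r^4)\geq\frac12$.

(2). Here $|d\tau|\leq\Lambda$ and $\tau\geq2\Lambda^2\geq2$. Hence $\frac{3}{4\tau}|d\tau|^2\leq\frac12$ and $\frac14|d\tau|^2\leq\tau^3$. For $x_0\geq0$, (\ref{main}) gives $\sec\geq\frac12q^2\geq\frac12(1+T)^{-2}$. \hfill$\Box$

\section{Geometry of the transnormal system on $\Sigma_\gamma$}

Fix $\gamma$. Let $D=\{x_0\geq0\}\subset S^n$ and $\tau=T-\Lambda x_0$. The set $D\cap\{r>0\}$ is the unit sphere bundle of the pullback of $\xi$ to
$$B=(Z\cap\{x_0\geq0\})\times S^8,\qquad g_B=g_Z+r^2g_{S^8(1/2)}.$$
Note that $\sec g_B\geq1$ and $\Hess_Bx_0=-x_0g_B$. The metric $g_\tau$ is determined by $g_B$, a metric connection $\nabla^0$ and the fiber radius $h$.

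Regard $\gamma$ as a gauge transformation over $B$. Choose a smooth function $\chi$ equal to $1$ near $[0,\frac14]$ and to $0$ near $[\frac12,1]$, and put
$$\nabla^1=\nabla^0+\chi(x_0)(\gamma^*\nabla^0-\nabla^0).$$
Let $g'_\tau$ be the metric determined by $g_B$, $\nabla^1$ and $h$. It agrees with $g_\tau$ near $\{r=0\}$, so it is a smooth metric on $D$. On $\{x_0\leq\frac14\}$ it equals $\widehat\gamma^*g_\tau$. The next estimate is of the kind used in \cite{SW90} and \cite{HLY26}.

\begin{lem}\label{south}
There is $\Lambda\geq1$ such that $\sec g'_\tau>0$ on $D$ for all sufficiently large $T$.
\end{lem}

\begin{proof}
Let $B_0\subset B$ be the compact set where $|x'|\leq\frac12$ and $\frac14\leq x_0\leq\frac12$. Away from the preimage of $B_0$, the metric $g'_\tau$ is locally isometric to $g_\tau$, and Theorem \ref{A} applies. So we work over $B_0$.

Put $\epsilon=T^{-1/2}$. Below, $C$ and the constants in $O(\cdot)$ do not depend on $\Lambda$ or $T$, provided that $T$ is large in terms of $\Lambda$. From $h^{-2}=T+r^{-2}-\Lambda x_0$ we get $h/\epsilon\to1$ as $T\to\infty$, $|d\log h|=O(\epsilon)$, and
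\begin{equation}\label{hess}
-\frac{\Hess_Bh}{h}=\frac{h^2}2\Hess_B(r^{-2}-\Lambda x_0)-3(d\log h)^2\geq\epsilon^2\Big(\frac\Lambda8-C\Big)g_B.
\end{equation}

We apply O'Neill's equations \cite[9.28]{Bes87} to the submersion onto $B$, with the notation (\ref{abm}). The fibers are umbilic with mean curvature vector $-\nabla\log h$. For basic $X_1,X_2$, the field $A_{X_1}X_2$ is a Killing field of each fiber and does not depend on $h$. Hence $A$ and its horizontal derivatives are $O(\epsilon)$. If $\nabla^V$ is the connection of the fiber, then $L=\langle\nabla^V_{U_1}(A_{X_1}X_2),U_2\rangle$ is skew in both pairs, and $|L|\leq C|a||b|$. Sorted by the number of vertical entries, the terms of $K(X_1+U_1,X_2+U_2)$ are
\begin{align*}
0:&\quad K_B(X_1,X_2)+O(\epsilon^2)|a|^2,\\
1:&\quad O(\epsilon)|a||m|,\\
2:&\quad -h^{-1}\Hess_Bh(m,m)+6L+O(\epsilon^2)(|m|^2+|a||b|),\\
3:&\quad O(\epsilon^2)|b||m|,\\
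4:&\quad h^{-2}(1-|dh|^2)|b|^2.
\end{align*}
Use $C\epsilon|a||m|\leq\frac14|a|^2+C^2\epsilon^2|m|^2$ and $C|a||b|\leq\frac14|a|^2+C^2|b|^2$. Together with (\ref{hess}), and with a larger $C$, this gives
$$K\geq\frac14|a|^2+\epsilon^2\Big(\frac\Lambda8-C\Big)|m|^2+\Big(\frac1{2\epsilon^2}-C\Big)|b|^2.$$
Choose first $\Lambda>8C$ and then $T$ large.
\end{proof}

The boundary of $D$ is slightly concave, so the second disk has to be convex by a definite amount. The slow parametrization in the next proof is borrowed from a construction of Colding and Naber for Ricci curvature \cite{CN13}.

\begin{lem}\label{cap}
Let $G_s$, $s\in[0,1]$, be a smooth family of metrics on $S^{n-1}$. Suppose that $G_0$ is the unit round metric, $\partial_sG_s\leq0$, and $\sec G_s\geq4k^2$ with $k>0$. Then the disk $D^n$ has a positively curved metric of the form $dt^2+f(t)^2G_{s(t)}$ whose boundary is $(S^{n-1},G_1)$, with principal curvatures at least $k$.
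\end{lem}

\begin{proof}
Note that $k\leq\frac12$. Choose $f$ on $[0,\infty)$ with $f=\sin t$ near $0$, $f''<0$ for $t>0$, and $f'=k+1/\log t$ for large $t$. Then $dt^2+f^2G_0$ is a positively curved metric on $\R^n$. Put $\mu=(t\log t)^{-1}$. As $t\to\infty$,
$$f\sim kt,\qquad f'/f\sim1/t,\qquad -f''/f\sim\mu^2/k.$$
Let $\psi$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Put $s=0$ for $t\leq t_1$, and
$$s(t)=\psi\big(\delta(\log\log t-\log\log t_1)\big)\quad\text{for }t\geq t_1.$$
With constants independent of $\delta\leq1$ and of large $t_1$,
$$0\leq\dot s\leq C\delta\mu,\qquad \ddot s=-\frac{\dot s}t\Big(1+\frac1{\log t}\Big)+O(\delta^2\mu^2).$$

The level sets have shape operator $\frac{f'}f\mathrm{id}+O(\delta\mu)$. For large $t_1$, the Gauss equation shows that planes tangent to them have curvature at least $(4k^2-k^2-o(1))/f^2\geq2/t^2$. By the Codazzi equation, the curvature components with exactly one entry $\partial_t$ are $O(\dot s/f)=O(\delta\mu/t)$. The quadratic form $K(\partial_t,\cdot)$ equals
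$$f^2\Big(-\frac{f''}fG_s-\Big(\frac{f'}f\dot s+\frac12\ddot s\Big)\partial_sG_s+O(\dot s^2)\Big).$$
For large $t_1$ we have $\frac{f'}f\dot s+\frac12\ddot s\geq-C\delta^2\mu^2$. Since $\partial_sG_s\leq0$, planes containing $\partial_t$ have curvature at least $\mu^2$ when $\delta$ is small.

Write a decomposable bivector as $\omega+\partial_t\wedge Y$, with $\omega$ and $Y$ tangent to a level set. Then $\omega$ is decomposable, and
$$K\geq\frac2{t^2}|\omega|^2-\frac{C\delta\mu}t|\omega||Y|+\mu^2|Y|^2.$$
This is positive for small $\delta$. Stop at a time $t_2$ near which $s\equiv1$, and multiply the metric by $f(t_2)^{-2}$. The boundary metric becomes $G_1$, and all its principal curvatures equal $f'(t_2)>k$.
\end{proof}

The last lemma is the sectional curvature version of Perelman's gluing theorem; see \cite{RW23}. We include a proof because we need to keep the coordinate $t$.

\begin{lem}\label{glue}
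Let $G_t$, $|t|\leq t_0$, be a continuous family of metrics on a closed manifold, smooth for $t\leq0$ and for $t\geq0$. Suppose that $dt^2+G_t$ has positive sectional curvature on both closed halves, and that $Q=\dot G_{0-}-\dot G_{0+}\geq0$. Then $G_t$ can be changed near $t=0$ so that $dt^2+G_t$ is smooth and positively curved.
\end{lem}

\begin{proof}
The curvature of a decomposable bivector $\omega+\partial_t\wedge Y$ is
$$K^{G_t}(\omega)-\tfrac14(\textstyle\bigwedge^2\dot G)(\omega,\omega)\pm d^\nabla\dot G(\omega,Y)+\big(-\tfrac12\ddot G+\tfrac14\dot GG^{-1}\dot G\big)(Y,Y).$$
Convolve $G_t$ in $t$ with an even mollifier $\psi_\delta$ that is supported in $[-\delta,\delta]$ and nonincreasing in $|t|$. Put $\theta=\int_{-\infty}^t\psi_\delta$, so that $\theta(1-\theta)\leq\delta\psi_\delta$. For $|t|\leq\delta$, the new family and its first two $t$-derivatives are
$$G_0,\qquad(1-\theta)\dot G_{0-}+\theta\dot G_{0+},\qquad(1-\theta)\ddot G_{0-}+\theta\ddot G_{0+}-\psi_\delta Q,$$
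up to errors that are $O(\delta)$ together with their tangential derivatives. Let $K_\pm$ be the one-sided curvatures at $t=0$. The new curvature of a unit bivector is
\begin{multline*}
(1-\theta)K_-+\theta K_++\tfrac14\theta(1-\theta)(\textstyle\bigwedge^2Q)(\omega,\omega)\\
+\big(\tfrac12\psi_\delta Q-\tfrac14\theta(1-\theta)QG_0^{-1}Q\big)(Y,Y)+O(\delta).
\end{multline*}
Since $0\leq QG_0^{-1}Q\leq CQ$, this is positive for small $\delta$. For $|t|\geq\delta$ the new family is $C^2$-close to the old one, and a fixed cutoff function joins the two.
\end{proof}

\noindent\textbf{Theorem 1.2.} \emph{Every $\Sigma_\gamma$ has a metric of positive sectional curvature with a transnormal function whose focal set consists of two points. For $n=16$ this function is isoparametric.}

\vspace{3mm}
\noindent\textbf{Proof:}
Fix $\Lambda$ as in Lemma \ref{south}. The map $\widehat\gamma$ identifies a collar of $(D,g'_\tau)$ isometrically with a collar of $(D,g_\tau)$, whose boundary is $(S^{n-1},g_T)$. With respect to the inward normal $\partial_{x_0}$, the shape operator of this boundary vanishes except on the vertical space. There it equals
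$$\partial_{x_0}\log h=\tfrac12\Lambda h^2\leq\frac{\Lambda}{2T}.$$
By (\ref{metric}) and Theorem \ref{A}(1), the family $G_s=g_{sT}$ on $S^{n-1}$ satisfies the hypotheses of Lemma \ref{cap} with $k=(8+8T)^{-1/2}$. Take $T$ so large that Lemma \ref{south} holds and $k\geq\Lambda/(2T)$. Glue the resulting disk to $(D,g'_\tau)$ by $\widehat\gamma$. The manifold obtained is $\Sigma_\gamma$, and Lemma \ref{glue} gives it a smooth metric of positive sectional curvature.

The function $\arcsin x_0$ has unit gradient on $(D,g'_\tau)$ away from the pole, since it comes from a distance function on $B$. It therefore continues the radial coordinate of the other disk to a function $t:\Sigma_\gamma\to[0,\ell]$ with $|\nabla t|=1$ away from the two centers. The smoothing preserves this property. The functions $t$ and $\ell-t$ are the distances from the centers, so $F=\cos(\pi t/\ell)$ is smooth and $|\nabla F|^2=(\pi/\ell)^2(1-F^2)$.

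Let $n=16$. On the filling disk and in the smoothing region the metric is $Spin(9)$-invariant. On the rest of $D$, both $r$ and $h$ depend only on $t$, and $\Delta t=8\dot r/r+7\dot h/h$. Hence $F$ is isoparametric. \hfill$\Box$

\section{The differentiable structure of $\Sigma_\gamma$}

Let $\pi_*^s$ denote the stable stems and let $\eta,\nu,\sigma$ be the Hopf classes. The Pontryagin-Thom construction gives a homomorphism $\Theta_n\to\pi_n^s/\im J$, $\Sigma\mapsto[\Sigma]$, with kernel $bP_{n+1}$. Moreover, $|\Theta_{16}|=2$, $|\Theta_{18}|=16$, $bP_{18}\cong\Z_2$ is generated by the Kervaire sphere, and $bP_{20}\cong\Z_{261632}$ \cite{KM63}.

We first consider gauge transformations supported near a single fiber. They give Milnor's plumbing spheres \cite{Mil59}. The relation between such spheres and Toda brackets goes back to Frank \cite{Fra68}, and we prove the form that we need.

Let $c:S^7\to SO(7)\subset SO(8)$ be given by $c(u)w=uw\overline u$. Stably, $c$ is twice a generator of $\pi_7(SO)$. Put $p=8+j$, take $\varphi\in\pi_p(S^7)$, and represent $\phi=c\circ\varphi$ by a map $\Oc\times\R^j\to SO(7)$ supported near the origin. Define $\gamma$ by letting $\phi(y,x')$ act on the coordinate $w$ of the line $\{(w,yw)\}$. Denote the resulting sphere by $\Sigma(\varphi)\in\Gamma_n$.

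\begin{prop}\label{toda}
If $\phi$ is trivial in $\pi_p(SO)$, then $[\Sigma(\varphi)]$ is represented by an element of the Toda bracket $\pm\langle\sigma,2\sigma,\varphi\rangle$.
\end{prop}

\begin{proof}
We ignore signs and write $\Sigma=\Sigma(\varphi)$. The coordinates $v=(y,x)\in D^{p+1}$ and $w\in S^7$ parametrize a tube around the great sphere $\{(w,0,0)\}\subset S^n$. Their framing differs from the standard one by $\beta(w)(y,x)=(yw,x)$, and $\beta$ stably generates $\pi_7(SO)$. Move the support of the twist to the boundary of the tube by an isotopy in the variable $v$. This gives
$$\Sigma=D^{p+1}\times S^7\cup_{\mathbf b\circ\mathbf a}S^p\times D^8,$$
where $\mathbf a(v,w)=(v,\phi(v)w)$ and $\mathbf b(v,w)=(\beta(w)v,w)$.

Form the disk bundle $D^{p+1}\times D_-^8\cup_{\mathbf b}D^{p+1}\times D_+^8$ over $S^8$. Attach a $(p+1)$-handle along $S^p\times D_-^8$ by $\mathbf a$. The result is a manifold $W\simeq S^8\vee S^{p+1}$ with boundary $\Sigma$. Define $R:W\to D_+^8/\partial D^8_+=S^8$ to be the projection on $D^{p+1}\times D_+^8$ and constant elsewhere. Since $\phi$ is stably trivial, the stable normal bundle of $W$ is $R^*\zeta$ for a generator $\zeta$ of $\widetilde{KO}(S^8)$. The Thom spectrum of $\zeta$ is $C\sigma=S^0\cup_\sigma e^8$. Thus $(\Sigma,R|_\Sigma)$, with the induced $\zeta$-structure, is zero in the bordism group $\pi_n(C\sigma)$.

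The preimage of $0\in D_+^8$ under $R|_\Sigma$ is $S^p\times0$, with the product framing. Since $\phi(v)1=1$ and $\beta(1)=\mathrm{id}$, this sphere bounds the disk $D^{p+1}\times\{1\}\cup S^p\times[0,1]$ in $\Sigma$. The framing induced by the disk differs from the product framing by $\phi$. Hence $R|_\Sigma$ represents
$$J\phi=Jc\circ E^8\varphi\in\pi_n(S^8),$$
where $E$ is suspension. So $(\Sigma,R|_\Sigma)$ is the connected sum of $(\Sigma,\mathrm{const})$ and $(S^n,J\phi)$. Let $i:S^0\to C\sigma$ be the bottom cell. Changing the $\zeta$-structure on an oriented homotopy sphere changes its class by an element of $i_*(\im J)$. It follows that
\begin{equation}\label{bord}
i_*[\Sigma]\equiv\pm[S^n,J\phi]\equiv\pm\,\omega\cdot\varphi\pmod{i_*(\im J)}.
\end{equation}
Here $\omega\in\pi_{15}(C\sigma)$ is the class of $(S^{15},Jc)$, which has a $\zeta$-structure because $\widetilde{KO}(S^{15})=0$.

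The map $Jc$ is a suspension, since $c$ takes values in $SO(7)$. So the preimage of a regular value lies in a disk over which $(Jc)^*\zeta$ is trivialized by a trivialization of $\zeta$ on a disk in $S^8$. The framing that the $\zeta$-structure induces on this preimage is therefore the usual one. Thus $\omega$ projects on the top cell of $C\sigma$ to the stable class of $Jc$, which is $2\sigma$. By the definition of the Toda bracket, $\omega\cdot\varphi\in i_*\langle\sigma,2\sigma,\varphi\rangle$. The kernel of $i_*$ is $\sigma\pi^s_{n-7}$, which lies in the indeterminacy of the bracket. Now (\ref{bord}) proves the proposition.
\end{proof}

To reach $bP_{n+1}$ we use the Cayley plane $M=D(\xi)\cup_{S^{15}}D^{16}$. The argument is in the spirit of the computations of inertia groups in \cite{Bru71} and \cite{KS07}. We need Haefliger's isotopy theorem, relative to the boundary (\cite{Hae61}, \cite{Dax72}):

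\emph{Let $e:P^k\to N^l$ be a neat embedding of a compact manifold. Suppose that $2l>3(k+1)$ and that $e$ is $(2k-l+2)$-connected. Then every neat embedding that agrees with $e$ near the boundary and is homotopic to $e$ relative to the boundary is isotopic to $e$ relative to the boundary.}

\begin{prop}\label{bp}
We have $bP_{18}\subset\Gamma_{17}$ and $2\,bP_{20}\subset\Gamma_{19}$.
\end{prop}

\begin{proof}
Let $j=1$ or $3$. Let $\Sigma$ be the Kervaire sphere if $j=1$, and twice the Milnor generator of $bP_{20}$ if $j=3$. The generator of $\pi_{j+1}(G/O)$ is a normal map to $D^{j+1}$, relative to the boundary. It has Kervaire invariant $1$ if $j=1$, and signature $\pm16$ if $j=3$. The manifold $M$ has Euler characteristic $3$ and signature $1$. By the product formula \cite{Bro72}, crossing this normal map with $M$ does not change its surgery obstruction.

By the surgery exact sequence \cite{Wal70}, $\Sigma$ therefore acts trivially on the base point of the structure set of $M\times D^j$ relative to the boundary. In other words, there is a diffeomorphism
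$$\Phi:(M\times D^j)\#\Sigma\longrightarrow M\times D^j$$
that is the identity near the boundary and is homotopic, relative to the boundary, to the map collapsing $\Sigma$. We take the connected sum inside $D^{16}\times D^j$.

The inclusion $S^8\times D^j\subset M\times D^j$ is $15$-connected, and $2(16+j)>3(9+j)$. By Haefliger's theorem and isotopy extension, we may assume that $\Phi$ is the identity on $S^8\times D^j$. By uniqueness of tubular neighborhoods, we may further assume that on $D(\xi)\times D^j$ it is given by a family $\gamma:D^j\to\mathcal G$ that is trivial near $\partial D^j$. Then $\Phi$ restricts to a diffeomorphism $(D^{16}\times D^j)\#\Sigma\to D^{16}\times D^j$. Its boundary value is $\gamma$ on $S^{15}\times D^j$ and the identity on $D^{16}\times S^{j-1}$. After a rescaling of $D^j$, this is the map (\ref{twist}) on the equator. Hence $\Sigma=\pm\Sigma_\gamma$.
\end{proof}

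\noindent\textbf{Theorem 1.4.} \emph{Positive sectional curvature exists on (1) every homotopy $16$-sphere; (2) exactly those homotopy $18$-spheres whose $\alpha$-invariant vanishes; (3) at least four homotopy $17$-spheres, including the Kervaire sphere, and all spheres in $2\,bP_{20}$.}

\vspace{3mm}
By Theorem \ref{B}, every element of $\Gamma_n$ admits positive sectional curvature. We use the following facts from Toda \cite[Chapter XIV]{Tod62}, in his notation:
\begin{align*}
\pi_{16}^s&=\Z_2\{\eta^*\}\oplus\Z_2\{\eta\rho\},&&\eta^*\in\langle\sigma,2\sigma,\eta\rangle,\\
\pi_{17}^s&=\Z_2^4\{\eta\eta^*,\nu\kappa,\eta^2\rho,\overline\mu\},\\
\pi_{18}^s&=\Z_8\{\nu^*\}\oplus\Z_2\{\eta\overline\mu\},&&\nu^*\in\langle\sigma,2\sigma,\nu\rangle.
\end{align*}
His multiplicative relations give
$$\sigma\pi_9^s+\pi_{15}^s\eta=\{0,\eta\rho\},\quad \sigma\pi_{10}^s+\pi_{15}^s\eta^2=\{0,\eta^2\rho\},\quad\sigma\pi_{11}^s+\pi_{15}^s\nu=0.$$
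These three subgroups are $\im J$ in degrees $16$, $17$ and $18$. So for $\varphi=\eta,\eta^2,\nu$, the bracket $\langle\sigma,2\sigma,\varphi\rangle$ is a single class modulo $\im J$. Proposition \ref{toda} applies in each case: $c$ is stably divisible by $2$, we have $2\eta=0$, and $\pi_{10}(SO)=0$.

\vspace{3mm}
\noindent\textbf{Proof of (1):}
We have $[\Sigma(\eta)]=\eta^*\neq0$ modulo $\im J$. Since $|\Theta_{16}|=2$, it follows that $\Gamma_{16}=\Theta_{16}$. \hfill$\Box$

\vspace{3mm}
\noindent\textbf{Proof of (2):}
The class $[\Sigma(\nu)]$ is an odd multiple of $\nu^*$, so it has order $8$. By Hitchin's theorem, every sphere of positive scalar curvature, and in particular every element of $\Gamma_{18}$, lies in $\ker\alpha$. This kernel has order $8$, because $\alpha$ is onto and $|\Theta_{18}|=16$. Hence $\Gamma_{18}=\ker\alpha$, and this group is generated by $\Sigma(\nu)$. The three conditions in the theorem are therefore equivalent. \hfill$\Box$

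\vspace{3mm}
\noindent\textbf{Proof of (3):}
By Proposition \ref{bp}, $\Gamma_{17}$ contains $bP_{18}$. It also contains $\Sigma(\eta^2)$, whose class $\eta\eta^*$ is nonzero modulo $\im J$. Hence $|\Gamma_{17}|\geq4$. The statement in dimension $19$ is the second inclusion of Proposition \ref{bp}. \hfill$\Box$

\begin{thebibliography}{GVWZ06}
\bibitem[Bes87]{Bes87} A. L. Besse, \emph{Einstein manifolds}, Springer, 1987.
\bibitem[Bro72]{Bro72} W. Browder, \emph{Surgery on simply-connected manifolds}, Springer, 1972.
\bibitem[Bru71]{Bru71} G. Brumfiel, \emph{Homotopy equivalences of almost smooth manifolds}, Comment. Math. Helv. 46 (1971).
\bibitem[Che73]{Che73} J. Cheeger, \emph{Some examples of manifolds of nonnegative curvature}, J. Differential Geom. 8 (1973).
\bibitem[CDN26]{CDN26} Z. Chen, S. Deng and J. Ni, \emph{Positive sectional curvature on all smooth 13-spheres}, arXiv:2611.10535.
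\bibitem[CDNZ26]{CDNZ26} Z. Chen, S. Deng, J. Ni and H. Zhang, \emph{Positive sectional curvature on homotopy nine-spheres}, arXiv:2610.03298.
\bibitem[CDZ26]{CDZ26} Z. Chen, S. Deng and H. Zhang, \emph{Positive sectional curvature on a family of exotic fifteen-spheres}, arXiv:2610.03310.
\bibitem[CN13]{CN13} T. H. Colding and A. Naber, \emph{Characterization of tangent cones of noncollapsed limits with lower Ricci bounds and applications}, Geom. Funct. Anal. 23 (2013).
\bibitem[Dax72]{Dax72} J.-P. Dax, \emph{\'Etude homotopique des espaces de plongements}, Ann. Sci. \'Ecole Norm. Sup. 5 (1972).
\bibitem[DHZ26]{DHZ26} S. Deng, Z. Hu and H. Zhang, \emph{Positive sectional curvature and non-isometric circle actions on a family of eleven-spheres}, arXiv:2609.32680.
\bibitem[Fra68]{Fra68} D. Frank, \emph{An invariant for almost-closed manifolds}, Bull. Amer. Math. Soc. 74 (1968).
\bibitem[GG26a]{GG26a} F. Galaz-Garc\'ia, \emph{Positive sectional curvature on the exotic 8-sphere and order-three homotopy 10-spheres}, arXiv:2609.38126.
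\bibitem[GG26b]{GG26b} F. Galaz-Garc\'ia, \emph{Positive sectional curvature on exotic spheres in infinitely many dimensions}, arXiv:2610.31528.
\bibitem[GKS20]{GKS20} S. Goette, M. Kerin and K. Shankar, \emph{Highly connected 7-manifolds and non-negative sectional curvature}, Ann. of Math. 191 (2020).
\bibitem[GM74]{GM74} D. Gromoll and W. Meyer, \emph{An exotic sphere with nonnegative sectional curvature}, Ann. of Math. 100 (1974).
\bibitem[GVWZ06]{GVWZ06} K. Grove, L. Verdiani, B. Wilking and W. Ziller, \emph{Non-negative curvature obstructions in cohomogeneity one and the Kervaire spheres}, Ann. Sc. Norm. Super. Pisa 5 (2006).
\bibitem[GZ00]{GZ00} K. Grove and W. Ziller, \emph{Curvature and symmetry of Milnor spheres}, Ann. of Math. 152 (2000).
\bibitem[GFL26]{GFL26} S. Guo, E. X. Fang and J. Lu, \emph{A two-stage construction of positive curvature on the Gromoll-Meyer sphere}, arXiv:2609.12882.
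\bibitem[Hae61]{Hae61} A. Haefliger, \emph{Plongements diff\'erentiables de vari\'et\'es dans vari\'et\'es}, Comment. Math. Helv. 36 (1961).
\bibitem[HLY26]{HLY26} Y.-H. He, Z. Liu and S.-T. Yau, \emph{Positive sectional curvature on all smooth 7-spheres}, arXiv:2609.29426.
\bibitem[Hit74]{Hit74} N. Hitchin, \emph{Harmonic spinors}, Adv. Math. 14 (1974).
\bibitem[KM63]{KM63} M. Kervaire and J. Milnor, \emph{Groups of homotopy spheres I}, Ann. of Math. 77 (1963).
\bibitem[KS07]{KS07} L. Kramer and S. Stolz, \emph{A diffeomorphism classification of manifolds which are like projective planes}, J. Differential Geom. 77 (2007).
\bibitem[Mil56]{Mil56} J. Milnor, \emph{On manifolds homeomorphic to the 7-sphere}, Ann. of Math. 64 (1956).
\bibitem[Mil59]{Mil59} J. Milnor, \emph{Differentiable structures on spheres}, Amer. J. Math. 81 (1959).
\bibitem[Ouy26]{Ouy26} Z. Ouyang, \emph{A positively curved metric on the Gromoll-Meyer sphere}, arXiv:2609.11484.
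\bibitem[PW08]{PW08} P. Petersen and F. Wilhelm, \emph{An exotic sphere with positive sectional curvature}, arXiv:0805.0812.
\bibitem[QT15]{QT15} C. Qian and Z. Z. Tang, \emph{Isoparametric functions on exotic spheres}, Adv. Math. 272 (2015).
\bibitem[QTY19]{QTY19} C. Qian, Z. Z. Tang and W. J. Yan, \emph{Extrinsic geometry of the Gromoll-Meyer sphere}, arXiv preprint, 2019.
\bibitem[RW23]{RW23} P. Reiser and D. J. Wraith, \emph{A generalization of the Perelman gluing theorem and applications}, arXiv preprint, 2023.
\bibitem[SW90]{SW90} M. Strake and G. Walschap, \emph{Connection metrics of nonnegative curvature on vector bundles}, Manuscripta Math. 66 (1990).
\bibitem[Tod62]{Tod62} H. Toda, \emph{Composition methods in homotopy groups of spheres}, Princeton University Press, 1962.
\bibitem[Wal70]{Wal70} C. T. C. Wall, \emph{Surgery on compact manifolds}, Academic Press, 1970.
\end{thebibliography}

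\end{document}
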